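\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[paper=a4paper,margin=3cm]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

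\title[A short proof of stiffness]{A short proof of stiffness for random dynamics on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the stiffness theorem of Cantat and Dujardin for area preserving automorphisms of real projective surfaces. The measure rigidity theorem of Brown and Rodriguez Hertz is replaced by the submodularity of Shannon entropy, and the theory of limit and laminar currents by Jensen's formula. The argument also applies on the complex surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Stationary measures}
Let $X$ be a smooth, connected, complex projective surface and let $\nu$ be a probability measure on its automorphism group $\Aut(X)$. We always assume that the support $S$ of $\nu$ is finite, and we write $\Gamma$ for the group generated by $S$. The measure $\nu$ is \textbf{symmetric} if $\nu(f)=\nu(f^{-1})$ for all $f$. A probability measure $\mu$ on $X$ is \textbf{stationary} if $\sum_f\nu(f)f_*\mu=\mu$, and \textbf{invariant} if $f_*\mu=\mu$ for all $f\in\Gamma$. Stationary measures govern the distribution of the random orbits $f_{n-1}\circ\cdots\circ f_0(x)$, where the $f_j$ are independent with law $\nu$. In Furstenberg's terminology \cite{furstenberg-stiffness}, the system is \textbf{stiff} when all of them are invariant.

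\subsection{Stiffness}
For large groups of automorphisms of tori, stiffness was obtained by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, and by Benoist and Quint \cite{BQ}. Brown and Rodriguez Hertz \cite{BRH} carried the exponential drift method of \cite{BQ} over to diffeomorphisms of real surfaces. In the area preserving case, they proved that \emph{a hyperbolic ergodic stationary measure is invariant as soon as its stable directions depend on the random itinerary}. Cantat and Dujardin analyzed this condition for algebraic actions, and deduced the following theorem.

\begin{mthm}[{\cite[Thm.~A]{CD}}]\label{mthm:real}
Let $X_\R$ be a real projective surface, and let $\nu$ be a symmetric probability measure on $\Aut(X_\R)$ with finite support. Assume that $\Gamma$ preserves an area form on $X(\R)$. Then an ergodic stationary measure on $X(\R)$ is invariant, or is supported on a proper $\Gamma$-invariant subvariety. In particular, if $\Gamma$ preserves no algebraic curve, every stationary measure on $X(\R)$ is invariant.
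\end{mthm}

Their proof combines the main theorem of \cite{BRH} with a detailed study of closed positive currents attached to random itineraries. Roda \cite{roda} later treated the complex surface, using the same currents and the factorization method of \cite{BEFRH}. Two recent approaches to stiffness avoid drift arguments. B\'enard and Zhang \cite{BZ} use sum-product estimates, under uniform expansion hypotheses. Frisch and Vigdorovich \cite{FV} give an elementary proof for $\mathsf{SL}_d(\Z)$ acting on the torus, based on the group law. Neither covers Theorem~\ref{mthm:real}, of which we know no proof other than the original one.

\subsection{Results}
Our purpose is to prove Theorem~\ref{mthm:real} from classical material alone. An ergodic stationary measure $\mu$ has two Lyapunov exponents $\lambda^-\leq\lambda^+$, and it is \textbf{hyperbolic} if $\lambda^-<0<\lambda^+$. It is \textbf{Zariski diffuse} if it charges no proper subvariety. The group $\Gamma$ is \textbf{non-elementary} if its image in the linear group of the N\'eron-Severi space contains a non-Abelian free group. Theorem~\ref{mthm:real} follows at once from a statement on the complex surface.

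\begin{mthm}\label{mthm:complex}
Let $X$ be a complex projective surface and $\nu$ a finitely supported probability measure on $\Aut(X)$. Assume that $\nu$ is symmetric or that $\Gamma$ is non-elementary. Then every ergodic, Zariski diffuse, stationary measure with $\lambda^++\lambda^-\geq0$ is invariant.
\end{mthm}

For hyperbolic measures and non-elementary groups without invariant curves, this is the invariance statement of \cite{roda}. Along the way we recover a second theorem of Cantat and Dujardin. If $\mu$ is hyperbolic, denote by $E^s(\omega,x)$ the stable direction at $x$ for the itinerary $\omega=(f_j)_{j\geq0}$. We say that the stable directions are \textbf{transverse} if
\[
E^s(\omega,x)\neq E^s(\omega',x)\quad\text{for $\nu^\N\times\nu^\N\times\mu$-almost every }(\omega,\omega',x).
\]

\begin{mthm}[{cf.\ \cite[Thm.~C]{CD}}]\label{mthm:alternative}
Assume that $\Gamma$ is non-elementary, and let $\mu$ be an ergodic, hyperbolic, Zariski diffuse, stationary measure. If the stable directions are not transverse, then $\mu$ is invariant and its fiber entropy is zero.
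\end{mthm}

\subsection{Ingredients of the proofs}
The main simplification is a direct proof that \emph{transversality and $\lambda^++\lambda^-\geq0$ imply invariance}. Take two independent products $g$ and $g'$ of length $n$, and suppose for instance that $\lambda^\pm=\pm\lambda$. Knowing one of the points $g(x)$, $g'(x)$ with a very small error $r$ locates $x$ up to $2^{n\lambda}r$; knowing both locates $x$ up to $2^{-n\lambda}r$. If $\mu$ were not invariant, submodularity would make the entropy of $\mu$ at scale $r$ a uniformly concave function of $\log(1/r)$ along an arithmetic progression. A non-negative function cannot behave in this way. Since $r\to0$ with $n$ fixed, the argument needs neither stable manifolds nor distortion estimates.

Submodularity across scales is a tool of the multislicing method of B\'enard and He \cite{BH} (see also \cite{BZ,lin}), and invariance is already obtained in \cite{BRH} by comparing stable and unstable entropies. The formula of Brown and Lee \cite{brown-lee} offers a heuristic explanation, which we shall not use. On a real surface it reads $\dim\mu=d^s+d^u$, where $\abs{\lambda^-}d^s-\lambda^+d^u$ is the Furstenberg entropy. Two transverse stable laminations should force $\dim\mu\geq2d^s$, and then this entropy must vanish.

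For Theorem~\ref{mthm:alternative} we keep the plan of \cite{CD}: cohomology shows that stable manifolds depend on the itinerary, and local complex geometry transfers this to stable directions. Both steps become shorter. In the first one, a telescoping sum shows that the Nevanlinna characteristic of a stable manifold, with respect to the cohomology class contracted by $\omega$, is bounded. This is Tate's argument for canonical heights (see \cite{kawaguchi} for sequences of maps), and it plays the role that Liouville's theorem has on affine surfaces \cite{CDM,nerriere}. It removes the construction of limit currents, the continuity of their potentials, and the intersection theory of laminar currents. In the second step, a qualitative form of a lemma of Bedford, Lyubich and Smillie \cite{BLS} and a partition due to Ma\~n\'e \cite{mane} replace the study of orders of contact and of conditional measures on stable manifolds.

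\subsection{Organization of the article}
\begin{enumerate}[--]
\item Section~\ref{sec:glossary} fixes the vocabulary.
\item Section~\ref{sec:entropy} contains the entropy argument.
\item Sections~\ref{sec:stable} and~\ref{sec:tangent} prove Theorem~\ref{mthm:alternative}.
\item Section~\ref{sec:stiffness} treats elementary groups and proves Theorems~\ref{mthm:real} and~\ref{mthm:complex}.
\end{enumerate}

\subsection{Further comments}
No result of \cite{CD}, \cite{BRH} or their successors is used. Besides basic ergodic theory and complex geometry, we quote the theorems of Oseledets and Pesin, Kesten's amenability criterion, and, for elementary groups only, the theorems of Bishop and Gizatullin. Each is stated where it is needed. We do not address the other results of \cite{CD}: the rigidity of invariant measures, the equidistribution of stable manifolds, and the extensions to measures $\nu$ of infinite support.

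\subsection{Conventions}
We write $\log$ for the logarithm in base $2$, $\ln$ for the natural one, and $t^+=\max(t,0)$. The unit disk of $\C$ is $\disk$. We fix a K\"ahler form $\kappa$ on $X$ whose class is ample; $\dist$ is the associated distance.

\section{Glossary of random dynamics}\label{sec:glossary}

\subsection{Skew products and exponents}
We refer to \cite[Chap.~I]{LQ} for this paragraph. Let $\mu$ be an ergodic stationary measure, that is, an extremal one. Put $\Omega=S^\N$. For $\omega=(f_j)\in\Omega$ and $x\in X$, set
\[
w_n=(f_0,\ldots,f_{n-1}),\qquad f^n_\omega=f_{n-1}\circ\cdots\circ f_0,\qquad x_n=f^n_\omega(x).
\]
We view these as random variables on $(\Omega\times X,\nu^\N\times\mu)$; each $x_n$ has law $\mu$. With $\sigma$ the shift, the map $(\omega,x)\mapsto(\sigma\omega,f_0(x))$ preserves $\nu^\N\times\mu$ and is ergodic. Its natural extension is the map $F$ given by the same formula on $\X=S^\Z\times X$, with an ergodic measure $m$ projecting to $\nu^\N\times\mu$. If $z\in\X$ projects to $(\omega,x)$, we say that $z$ is \textbf{above} $(\omega,x)$.

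By the Oseledets theorem, the two singular values of $D_xf^n_\omega$ are almost surely $2^{n\lambda^\pm+o(n)}$, and $\frac1n\log\abs{D_xf^n_\omega v}$ tends to $\lambda^-$ or $\lambda^+$ for every $v\neq0$. If $\lambda^-<\lambda^+$, the vectors of exponent $\lambda^-$ span a complex line $E^s(\omega,x)$, which is the limit of the lines least expanded by $D_xf^n_\omega$.

\subsection{A maximum principle}
The next two statements are standard.

\begin{lem}\label{lem:maximum}
Let $\Gamma$ act on a set $E$, and let $p\colon E\to[0,\infty)$ be summable and not identically zero. If $p(e)=\sum_f\nu(f)p(f^{-1}e)$ for all $e$, then the set where $p$ is maximal is finite, non-empty and $\Gamma$-invariant. The same holds with $f$ in place of $f^{-1}$.
\end{lem}

\begin{proof}
By summability this set is finite and non-empty. Each $f^{-1}$, $f\in S$, maps it into itself, hence onto itself.
\end{proof}

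\begin{cor}\label{cor:diffuse}
If $\mu$ is not Zariski diffuse, then it is the uniform measure on a finite $\Gamma$-invariant set, or it is supported on a $\Gamma$-invariant algebraic curve.
\end{cor}

\begin{proof}
Let $d\in\{0,1\}$ be the least dimension of a subvariety of positive measure. The function $Y\mapsto\mu(Y)$ is summable on the set of irreducible subvarieties of dimension $d$. The union of those which maximize it is invariant, so it has full measure by ergodicity.
\end{proof}

\subsection{Entropies}
We denote by $H$ the Shannon entropy, and by $I(U;V)=H(U)-H(U\mid V)$ the mutual information. The \textbf{fiber entropy} of $\mu$ is the supremum, over finite Borel partitions $\mathcal A$ of $X$, of $\lim\frac1nH(\mathcal A(x_0),\ldots,\mathcal A(x_{n-1})\mid w_n)$. The \textbf{Furstenberg entropy} \cite{furstenberg-products} is $h=I(f_0;x_1)$. We recall its two basic properties.

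\begin{lem}\label{lem:furstenberg}
The measure $\mu$ is invariant if and only if $h=0$. Moreover $I(w_n;x_n)=nh$ for all $n\geq1$.
\end{lem}

\begin{proof}
The law of $x_1$ given $f_0=f$ is $f_*\mu$, so invariance means that $f_0$ and $x_1$ are independent. Next, $f_n$ is invertible and independent of $(w_n,x_n)$, so the chain rule gives
\[
I(w_{n+1};x_{n+1})=I(f_n;x_{n+1})+I(w_n;x_{n+1}\mid f_n)=h+I(w_n;x_n).\qedhere
\]
\end{proof}

\section{Transverse stable directions}\label{sec:entropy}

\begin{thm}\label{thm:entropy}
An ergodic stationary measure $\mu$ is invariant in each of the following cases:
\begin{enumerate}[\em (a)]
\item $\lambda^-\geq0$;
\item $\mu$ is hyperbolic, $\lambda^++\lambda^-\geq0$, and the stable directions are transverse.
\end{enumerate}
\end{thm}

Case (a) is the invariance principle of Crauel \cite{crauel}; it comes here at no extra cost.

\subsection{Two entropy estimates}
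Embed $X$ smoothly in some $\R^N$. For a point $y$ of $\R^N$ or $\R^{2N}$, let $[y]_k$ be the half-open dyadic cube of side $2^{-k}$ containing $y$. If $\Phi$ is a $C^1$ embedding of $X$ in $\R^N$ or $\R^{2N}$, set
\[
s_\Phi(x)=\min\{\abs{D_x\Phi(v)}\;;\;v\in T_xX,\ \abs v=1\}>0,
\]
the norms being Euclidean.

\begin{lem}\label{lem:covering}
There is a constant $C$, depending only on $N$, such that for every such $\Phi$, every $j\in\Z$, and $x$ of law $\mu$,
\[
\limsup_{k\to\infty}H\big([x]_{k+j}\;\big\vert\;[\Phi(x)]_k\big)\leq C+N\int(j-\log s_\Phi)^+\,d\mu .
\]
\end{lem}

\begin{proof}
Since $X$ is compact and $\Phi$ is a $C^1$ embedding, there is $\delta>0$ such that $\abs{\Phi(x)-\Phi(y)}\leq\delta$ implies $\abs{x-y}\leq2\abs{\Phi(x)-\Phi(y)}/s_\Phi(x)$. So, for $k$ large and all $x$, the set of $y$ with $[\Phi(y)]_k=[\Phi(x)]_k$ lies in a ball of radius $2\sqrt{2N}\,2^{-k}/s_\Phi(x)$. It meets at most $(2+4\sqrt{2N}\,2^j/s_\Phi(x))^N$ dyadic cubes of side $2^{-k-j}$. The conditional entropy is at most the mean of the logarithm of this number.
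\end{proof}

\begin{lem}\label{lem:submodular}
If $A$, $B$, $U$, $U'$ are random variables taking finitely many values, then
\[
H(A)+H(B)\leq H(U)+H(U')+H(A\mid U)+H(A\mid U')+H(B\mid U,U').
\]
\end{lem}

\begin{proof}
By submodularity, $H(A)+H(A,U,U')\leq H(A,U)+H(A,U')$. On the other hand $H(B)\leq H(A,U,U')+H(B\mid U,U')$. Add these inequalities.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}
Let $(\omega,\omega',x)$ have law $\nu^\N\times\nu^\N\times\mu$. Put $g=f^n_\omega$ and $g'=f^n_{\omega'}$, so that $(g,g')$ embeds $X$ in $\R^{2N}$. Set $\chi=\max(0,-\lambda^-)$ and $a=\lfloor n\chi\rfloor$.

\smallskip
\textbf{Step 1.--} We claim that, almost surely,
\begin{equation}\label{eq:conorms}
\liminf_{n\to\infty}\frac1n\log s_g(x)\geq-\chi\qquad\text{and}\qquad\liminf_{n\to\infty}\frac1n\log s_{(g,g')}(x)\geq\chi .
\end{equation}
These limits do not depend on the metric, so we may compute them with $\kappa$. The first one equals $\lambda^-$. In case (a), the second inequality follows from $s_{(g,g')}\geq s_g$. In case (b), let $E_n$ and $E'_n$ be the lines least expanded by $D_xg$ and $D_xg'$. Their limits are distinct, so there is $c>0$ such that, for large $n$, every unit vector $v$ is at distance at least $c$ from $E_n$ or from $E'_n$. Accordingly $\abs{D_xg(v)}\geq c\norm{D_xg}$ or $\abs{D_xg'(v)}\geq c\norm{D_xg'}$. The second limit is therefore at least $\lambda^+\geq\chi$, and the claim is proved.

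Since $S$ is finite, the sequences in \eqref{eq:conorms} are uniformly bounded. By dominated convergence,
\[
\e_n:=3C+N\,\mathbb E\Big(2\big(-a-\log s_g(x)\big)^++\big(a-\log s_{(g,g')}(x)\big)^+\Big)=o(n).
\]

\textbf{Step 2.--} Fix $n$ and set $H_k=H([x]_k)$. For each fixed pair of words defining $g$ and $g'$, apply Lemma~\ref{lem:submodular} to the following functions of $x$:
\[
A=[x]_{k-a},\qquad B=[x]_{k+a},\qquad U=[g(x)]_k,\qquad U'=[g'(x)]_k .
\]
Then average over the finitely many pairs of words. By Lemma~\ref{lem:covering}, the upper limit as $k\to\infty$ of the sum of the three averaged conditional entropies is at most $\e_n$. Since $x_n$ has law $\mu$, the averages of $H(U)$ and $H(U')$ are both equal to
\[
H([x_n]_k\mid w_n)=H_k-I(w_n;[x_n]_k).
\]
By martingale convergence and Lemma~\ref{lem:furstenberg}, $I(w_n;[x_n]_k)$ tends to $nh$ as $k\to\infty$. Thus
\begin{equation}\label{eq:concavity}
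\limsup_{k\to\infty}\,(H_{k-a}-2H_k+H_{k+a})\leq\e_n-2nh .
\end{equation}
If the left hand side were negative, the second differences of $j\mapsto H_{ja}$ would eventually be less than a negative constant, and $H_{ja}$ would tend to $-\infty$. Entropy being non-negative, we get $2nh\leq\e_n$ for every $n$. Hence $h=0$, and $\mu$ is invariant. \qed

\begin{rem}
The same proof applies to $C^1$ diffeomorphisms of a closed real surface.
\end{rem}

\section{Stable manifolds and cohomology}\label{sec:stable}

In this section and the next one, $\mu$ is ergodic and hyperbolic.

\subsection{Stable disks}
We use Pesin's stable manifold theorem in the following form.

\begin{thm}[Pesin]\label{thm:pesin}
There are a constant $\theta\in(0,1)$ and, on an $F$-invariant subset of $\X$ of full measure, a measurable function $r>0$ with $\theta\leq r\circ F/r\leq\theta^{-1}$ and a measurable family of holomorphic embeddings $\gamma_z\colon\disk\to X$, with images $\Delta_z$, such that for $z$ above $(\omega,x)$:
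\begin{enumerate}[\em (1)]
\item $\gamma_z(0)=x$, $\gamma_z'(0)\in E^s(\omega,x)$, and $\abs{\gamma'_z}\leq1$;
\item $f_0\circ\gamma_z=\gamma_{F(z)}\circ\beta_z$, where $\beta_z\colon\disk\to\disk$ is holomorphic and $\abs{\beta_z(\zeta)}\leq\theta^2\abs\zeta$;
\item if $\dist(f^n_\omega(y),x_n)\leq r(F^nz)$ for all $n\geq0$, then $y\in\Delta_z$.
\end{enumerate}
\end{thm}

This is the usual statement in Lyapunov charts; see \cite{LY} for one diffeomorphism and \cite[Chap.~III and VI]{LQ} for random ones. Each chart contains a ball of slowly varying radius $r(z)$, and $\Delta_z$ is the set of points whose forward orbit stays in the charts; it is a graph over the stable axis. The graphs are holomorphic because the charts can be built from holomorphic coordinates. From now on, all points $z$ are taken in the set given by the theorem.

\begin{lem}\label{lem:disks}
Let $z$ be above $(\omega,x)$.
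\begin{enumerate}[\em (1)]
\item If $\tilde z$ is above $(\omega,\tilde x)$, then $\Delta_z$ and $\Delta_{\tilde z}$ have the same germ at each of their common points. In particular the germ of $\Delta_z$ at $x$ depends only on $(\omega,x)$; we denote it by $W^s_\loc(\omega,x)$.
\item There is an injective holomorphic immersion $\phi\colon\C\to X$, with $\phi(0)=x$, which parametrizes $W^s_\loc(\omega,x)$ near $0$, and such that $\abs{(f^n_\omega\circ\phi)'}\to0$ locally uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
Both facts are classical. The embedded disks $W_n=(f^n_\omega)^{-1}(\Delta_{F^nz})$ form an increasing sequence. The sets $f^n_\omega(\Delta_z)$ and $f^n_\omega(\Delta_{\tilde z})$ have diameter at most $2\theta^{2n}$, whereas $r(F^nz)\geq\theta^nr(z)$. If they meet, Theorem~\ref{thm:pesin}(3) shows that $\Delta_{\tilde z}\subset W_n$ for large $n$. Then $\Delta_z$ and $\Delta_{\tilde z}$ are open subsets of the same embedded disk, which proves (1).

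The increasing union of the $W_n$ is a simply connected, non-compact Riemann surface. The maps $(f^n_\omega)^{-1}\circ\gamma_{F^nz}$ send $\disk$ into it and $0$ to $x$, and their derivatives at $0$ have norm at least $\theta^{-2n}\abs{\gamma'_z(0)}$. By the Schwarz lemma this surface is not a disk, so it is parametrized by $\C$. A compact subset of it lies in some $W_j$, and the diameter of $f^n_\omega(W_j)$ tends to $0$. The Cauchy estimates give (2).
\end{proof}

The jets of $W^s_\loc(\omega,x)$ are measurable functions of $(\omega,x)$, so equality of two such germs is a measurable condition. The rest of the section proves the following result.

\begin{thm}\label{thm:distinct}
If $\Gamma$ is non-elementary and $\mu$ is Zariski diffuse, then $W^s_\loc(\omega,x)\neq W^s_\loc(\omega',x)$ for almost every $(\omega,\omega',x)$.
\end{thm}

\subsection{The contracted class}\label{par:NS}
By the Hodge index theorem, the intersection form on the N\'eron-Severi space $\NS(X;\R)$ has signature $(1,\rho-1)$. The image $\Gamma^*$ of $\Gamma$ in its orthogonal group preserves a lattice and the cone
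\[
\mathcal C=\{c\in\NS(X;\R)\;;\;c^2>0,\ c\cdot[\kappa]>0\}.
\]
So $\Gamma^*$ is a discrete group of isometries of the hyperbolic space $\pp(\mathcal C)$. Such a group falls into one of three types (see \cite{ratcliffe} or \cite[Thm.~3.2]{cantat-survey}):
\begin{enumerate}[(i)]
\item it is finite or virtually cyclic;
\item it is virtually Abelian, contains a parabolic element, and preserves the isotropic line fixed by this element;
\item it contains a non-Abelian free group and preserves no finite non-empty set of isotropic lines.
\end{enumerate}
The last one is the non-elementary type.

\begin{lem}\label{lem:class}
Assume that $\Gamma$ is non-elementary. For almost every $\omega$ there is a class $e(\omega)\in\NS(X;\R)$ such that $(f^n_\omega)_*e(\omega)$ tends to $0$ exponentially fast. These classes can be chosen so that $e(\omega)+e(\omega')\in\mathcal C$ for almost every $(\omega,\omega')$.
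\end{lem}

\begin{proof}
Put $M_n=(f^n_\omega)_*\in\Gamma^*$. By Kesten's criterion (\cite{kesten}, and \cite{DG} without symmetry), convolution by a probability measure whose support generates a non-amenable group has spectral radius less than $1$ on $\ell^2$ of that group. So there is $b>0$ such that, for large $n$, each value of $M_n$ has probability at most $2^{-bn}$. There are $O(R^{\rho^2})$ integral matrices of norm at most $R$. Hence $\norm{M_n}\geq2^{bn/(2\rho^2)}$ with probability tending to $1$, and the top Lyapunov exponent of $(M_n)$ is positive. As $\abs{\det M_n}=1$, the bottom one is negative.

By the Oseledets theorem, the space $\ell(\omega)$ of classes $c$ such that $M_nc\to0$ exponentially fast is non-zero. Its elements satisfy $c^2=(M_nc)^2\to0$, so it is an isotropic line. Let $e(\omega)$ be its generator with $e(\omega)\cdot[\kappa]=1$. Since $(f_0)_*\ell(\omega)=\ell(\sigma\omega)$, the function $p(\ell)=\nu^\N\{\omega\,;\,\ell(\omega)=\ell\}$ satisfies $p(\ell)=\sum_f\nu(f)p(f_*\ell)$. By Lemma~\ref{lem:maximum} and (iii), $p$ vanishes identically. Thus $e(\omega)$ and $e(\omega')$ almost surely span distinct rays of $\partial\mathcal C$, and their sum is in $\mathcal C$.
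\end{proof}

\subsection{Characteristic functions}
Represent each $c\in\NS(X;\R)$ by a smooth closed real $(1,1)$-form $\Theta(c)$, linearly in $c$, with $\Theta([\kappa])=\kappa$. The \textbf{characteristic function} of a holomorphic map $\phi\colon\C\to X$ is
\[
T_\phi(R,c)=\int_{\abs\zeta<R}\ln\frac R{\abs\zeta}\;\phi^*\Theta(c).
\]
With $dd^c=\frac i\pi\partial\bar\partial$, Jensen's formula reads
\begin{equation}\label{eq:jensen}
\int_{\abs\zeta<R}\ln\frac R{\abs\zeta}\;dd^cv=\frac1{2\pi}\int_0^{2\pi}v(Re^{it})\,dt-v(0).
\end{equation}

\begin{lem}\label{lem:unbounded}
For every $c\in\mathcal C$ there is an algebraic curve $Y_c\subset X$ such that $T_\phi(R,c)\to+\infty$ as $R\to\infty$, whenever $\phi$ is non-constant and $\phi(0)\notin Y_c$.
\end{lem}

\begin{proof}
As $\mathcal C$ is open, $c-\e[\kappa]$ is a positive combination of integral classes of $\mathcal C$ for some $\e>0$. By Riemann-Roch, each of these classes has an effective multiple \cite[Cor.~V.1.8]{hartshorne}. So $c=\e[\kappa]+\sum t_i[Y_i]$, with $t_i>0$ and $Y_i$ effective. Let $Y_c$ be the union of the $Y_i$. Choose a section $s_i$ defining $Y_i$, and a Hermitian metric of curvature $\Theta([Y_i])$ with $\norm{s_i}\leq1$. Then $\phi^*\Theta([Y_i])\geq-dd^c\ln\norm{s_i\circ\phi}$, and \eqref{eq:jensen} gives $T_\phi(R,[Y_i])\geq\ln\norm{s_i(\phi(0))}>-\infty$. Finally $T_\phi(R,[\kappa])\to+\infty$, because $\phi^*\kappa$ is non-negative and non-zero.
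\end{proof}

\begin{lem}\label{lem:bounded}
Let $\phi$ be as in Lemma~\ref{lem:disks} and $e(\omega)$ as in Lemma~\ref{lem:class}. Then $T_\phi(R,e(\omega))$ is a bounded function of $R$.
\end{lem}

\begin{proof}
For $f\in S$, the $dd^c$-lemma gives $f^*\Theta(f_*c)-\Theta(c)=dd^cu_{f,c}$, where $u_{f,c}$ is smooth and linear in $c$. By \eqref{eq:jensen}, there is a constant $K$ such that
\[
\abs{T_{f\circ\psi}(R,f_*c)-T_\psi(R,c)}\leq2\norm{u_{f,c}}_\infty\leq K\abs c
\]
for all $f\in S$, all $c$, all $R$, and all holomorphic maps $\psi\colon\C\to X$. Summing along $\omega$, with $e_j=(f^j_\omega)_*e(\omega)$, we get
\[
\abs{T_\phi(R,e(\omega))}\leq\abs{T_{f^n_\omega\circ\phi}(R,e_n)}+K\sum_{j\geq0}\abs{e_j}.
\]
For fixed $R$, the first term on the right tends to $0$ as $n\to\infty$, by Lemma~\ref{lem:disks}(2). The second one is finite and independent of $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:distinct}}
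Fix a typical pair $(\omega,\omega')$, and put $c=e(\omega)+e(\omega')\in\mathcal C$. Since $\mu$ is Zariski diffuse, a typical point $x$ is not on $Y_c$. Let $\phi$ and $\psi$ be the immersions that Lemma~\ref{lem:disks} attaches to $(\omega,x)$ and $(\omega',x)$, and suppose that they parametrize the same germ at $x$.

Glue two copies of $\C$ by identifying $\zeta$ in the first one with $\zeta'$ in the second one whenever $\phi$ near $\zeta$ and $\psi$ near $\zeta'$ parametrize the same germ of curve. This identifies two non-empty open sets by a biholomorphism, whose graph is closed by the identity principle. We get a connected Riemann surface $\Sigma$, and a holomorphic map $\iota\colon\Sigma\to X$ extending $\phi$ and $\psi$. As $\Sigma$ contains $\C$ as an open subset, uniformization leaves two possibilities.
\begin{enumerate}[--]
\item Both copies of $\C$ are equal to $\Sigma$. Then $\phi(\zeta)=\psi(b\zeta)$ for some $b\neq0$, so that $T_\phi(R,\cdot)=T_\psi(\abs bR,\cdot)$.
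\item $\Sigma$ is the Riemann sphere, and each copy omits one point. Then, for any class $c'$, both $T_\phi(R,c')$ and $T_\psi(R,c')$ are equal to $(\ln R)\int_\Sigma\iota^*\Theta(c')+O(1)$ as $R\to\infty$.
\end{enumerate}
By Lemma~\ref{lem:bounded}, $T_\psi(R,e(\omega'))$ is bounded. In both cases it follows that $T_\phi(R,e(\omega'))$ is bounded. So is $T_\phi(R,e(\omega))$, hence also $T_\phi(R,c)$. This contradicts Lemma~\ref{lem:unbounded}. \qed

\section{Tangent stable directions}\label{sec:tangent}

Given $\delta>0$, we say that a measurable set $G\subset\X$ is \textbf{$\delta$-sparse} if it has the following property: whenever $z,\tilde z\in G$ are above $(\omega,x)$ and $(\omega,\tilde x)$, with $\tilde x\in\Delta_z$ and $\dist(x,\tilde x)\leq\delta$, we have $\tilde x=x$. Theorem~\ref{mthm:alternative} is the combination of Theorem~\ref{thm:distinct} and of the next two propositions.

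\begin{pro}\label{pro:sparse}
Suppose that, with positive probability, the germs $W^s_\loc(\omega,x)$ and $W^s_\loc(\omega',x)$ are tangent and distinct. Then for some $\delta>0$ there is a $\delta$-sparse set of positive measure.
\end{pro}

\begin{pro}\label{pro:coding}
If there is a $\delta$-sparse set of positive measure, then $\mu$ is invariant and its fiber entropy is zero.
\end{pro}

\subsection{Tangencies are isolated}
The following lemma is a form of \cite[Lem.~6.4]{BLS}. A quantitative version, based on the Harnack inequality, appears in \cite[\S9]{CD}.

\begin{lem}\label{lem:BLS}
Let $u$ and $v_j$, $j\geq1$, be holomorphic functions on $\disk$, with $u(0)=0$, $u\not\equiv0$, and $0<\abs{v_j}<1$. There is no sequence $\xi_j\to0$ such that $v_j(\xi_j)=u(\xi_j)$ and $v_j'(\xi_j)=u'(\xi_j)$ for all $j$.
\end{lem}

\begin{proof}
Suppose there is one; then $\xi_j\neq0$. A logarithm of $v_j$ takes its values in the left half-plane, so the Schwarz lemma gives $\vert v_j'/v_j\vert\leq4\ln(1/\abs{v_j})$ on $\frac12\disk$. Let $k$ be the order of $u$ at $0$. At $\xi_j$, the left hand side is equivalent to $k/\abs{\xi_j}$ and the right hand side to $4k\ln(1/\abs{\xi_j})$. This is impossible.
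\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:sparse}]
By Lusin's theorem there is a compact set $\Lambda\subset\X$, of measure as close to $1$ as we wish, on which $z\mapsto\gamma_z$ is continuous for locally uniform convergence. By Fubini's theorem, we can then fix an itinerary $\omega'$ and a compact set $G_0\subset\Lambda$ of positive measure such that, for every $z\in G_0$ above $(\omega,x)$,
\begin{enumerate}[--]
\item some point of $\Lambda$ is above $(\omega',x)$;
\item $W^s_\loc(\omega,x)$ and $W^s_\loc(\omega',x)$ are tangent and distinct.
\end{enumerate}
For $z\in G_0$ above $(\omega,x)$, let $Q(z)$ be the set of $y\in\Delta_z\setminus\{x\}$ such that some point of $G_0$ is above $(\omega,y)$. We claim that $Q(z)$ does not accumulate at $x$.

Suppose that $y_j\in Q(z)$ tends to $x$. Pick $z'_j\in\Lambda$ above $(\omega',y_j)$. After extraction, $z'_j$ tends to a point $z'\in\Lambda$ above $(\omega',x)$. By Lemma~\ref{lem:disks}(1), the germ of $\Delta_z$ at $y_j$ is $W^s_\loc(\omega,y_j)$, so $\Delta_z$ is tangent to $\Delta_{z'_j}$ at $y_j$. Take coordinates $(\xi,\eta)$ centered at $x$ in which $\Delta_{z'}$ is $\{\eta=0\}$. Over a small disk in the $\xi$-axis, which we rescale to $\disk$, the curve $\Delta_z$ is, near $x$, the graph of a function $u\not\equiv0$ with $u(0)=0$. Write $y_j=(\xi_j,u(\xi_j))$. Since $\gamma_{z'_j}\to\gamma_{z'}$, the small disk can be chosen so that, for large $j$, $\Delta_{z'_j}$ contains the graph over it of a function $v_j$ passing through $y_j$, with $v_j\to0$ uniformly. For large $j$ we have $v_j(\xi_j)=u(\xi_j)\neq0$. By Lemma~\ref{lem:disks}(1), applied to $z'$ and $z'_j$, the function $v_j$ then has no zero at all. This contradicts Lemma~\ref{lem:BLS} and proves the claim.

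Let $B_\delta$ be the set of $z\in G_0$ such that $Q(z)$ contains a point at distance at most $\delta$ from $x$. It is measurable, being the projection of a $\sigma$-compact subset of $G_0\times G_0\times\disk$. By the claim, $B_\delta$ decreases to the empty set as $\delta\to0$. So, for small $\delta$, the $\delta$-sparse set $G_0\setminus B_\delta$ has positive measure.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:coding}}
This proposition plays the role of \cite[Prop.~11.1]{BRH}. We prove it with Ma\~n\'e's partition \cite{mane}.

\smallskip
\textbf{Step 1.--} We construct a process of finite entropy whose future determines $x$. Let $G$ be $\delta$-sparse, with $m(G)>0$. Shrinking $G$ and $\delta$, we may assume that $r\geq\delta$ on $G$. Let $L\geq\theta^{-1}$ be a Lipschitz constant for all elements of $S$. For each $n\geq1$, choose a partition $\mathcal P_n$ of $X$ into $O(L^{4n})$ Borel sets of diameter at most $\delta L^{-n}$. Let $\tau$ be the first return time to $G$, and let $\mathcal A$ be any finite Borel partition of $X$. Define
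\[
Z(z)=\begin{cases}\big(f_0,\ \mathcal A(x),\ \tau(z),\ \mathcal P_{\tau(z)}(x)\big)&\text{if }z\in G,\\ \big(f_0,\ \mathcal A(x)\big)&\text{otherwise,}\end{cases}
\qquad Z_n=Z\circ F^n .
\]
By Kac's lemma, the integer valued variable $\tau\mathbf 1_G$ is integrable, so it has finite entropy. Given that it equals $n$, $Z$ takes $O(L^{4n})$ values. Therefore $H(Z)<\infty$.

Almost every forward orbit visits $G$ infinitely often. Let $z$ and $\tilde z$ have this property, with $Z_n(z)=Z_n(\tilde z)$ for all $n\geq0$. They are above points $(\omega,x)$ and $(\omega,\tilde x)$ with the same $\omega$, and they visit $G$ at the same times. Let us show that $\tilde x=x$. The maps $f^n_\omega$ being injective, we may assume that $z,\tilde z\in G$. If $p<q$ are consecutive visit times and $p\leq j<q$, then
\[
\dist(x_j,\tilde x_j)\leq L^{j-p}\,\delta L^{-(q-p)}\leq\theta^{q-j}\delta\leq\theta^{q-j}r(F^qz)\leq r(F^jz).
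\]
By Theorem~\ref{thm:pesin}(3), $\tilde x\in\Delta_z$. As $\dist(x,\tilde x)\leq\delta$ and $G$ is $\delta$-sparse, $\tilde x=x$.

\smallskip
\textbf{Step 2.--} Write $Z_i^j=(Z_i,\ldots,Z_j)$. Our probability spaces are standard, so Step~1 shows that $x_n$ is almost surely a measurable function of $Z_n^\infty$. By the chain rule and stationarity,
\[
I(Z_0^{n-1};x_n)\leq I(Z_0^{n-1};Z_n^\infty)=H(Z_0^{n-1})-nH(Z_0\mid Z_1^\infty)=o(n),
\]
because $H(Z_0\mid Z_1^\infty)$ is the entropy rate of the process. On the other hand, $Z_0^{n-1}$ determines $w_n$ and $\alpha_n=(\mathcal A(x_0),\ldots,\mathcal A(x_{n-1}))$, and $\alpha_n$ is a function of $(w_n,x_n)$. So
\[
I(Z_0^{n-1};x_n)\geq I(w_n;x_n)+I(\alpha_n;x_n\mid w_n)=nh+H(\alpha_n\mid w_n).
\]
Thus $h=0$ and, $\mathcal A$ being arbitrary, the fiber entropy is zero. \qed

\section{Stiffness}\label{sec:stiffness}

\subsection{Elementary groups}
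This is the only place where the symmetry of $\nu$ is needed.

\begin{pro}\label{pro:elementary}
If $\nu$ is symmetric and $\Gamma$ is elementary, then no ergodic, Zariski diffuse, stationary measure $\mu$ is hyperbolic.
\end{pro}

\begin{proof}
The group $\Gamma^*$ is of type (i) or (ii) in \S\ref{par:NS}.

\smallskip
\textbf{Case (i).--} A symmetric, finitely supported random walk on a finite or virtually cyclic group is recurrent \cite[\S3]{woess}. So, for a typical $\omega$, there is a sequence $n_j\to\infty$ such that $g_j=f^{n_j}_\omega$ fixes $[\kappa]$. The graphs of the $g_j$ in $X\times X$ all have the same volume $\frac12\int(\kappa+g_j^*\kappa)^2$. As in Lieberman's work on automorphism groups \cite{lieberman}, we apply Bishop's theorem \cite[\S\S15--16]{chirka}: \emph{in a compact K\"ahler manifold, a sequence of analytic sets of the same pure dimension and of bounded volume has a subsequence which converges to an effective analytic cycle in the sense of currents, and to its support in the Hausdorff topology}.

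The limit of our graphs has degree $1$ over the first factor. Hence there is a proper subvariety $Y\subset X$ such that its support has a single point $(x,y)$ above each $x\notin Y$. By Hausdorff convergence, for large $j$ the $g_j$ map a fixed neighborhood of such an $x$ into a coordinate ball around $y$. By the Cauchy estimates, $\norm{D_xg_j}$ is bounded. Since $\mu(Y)=0$, we get $\lambda^+\leq0$.

\smallskip
\textbf{Case (ii).--} We use Gizatullin's theorem (\cite{gizatullin}; see \cite[\S2]{cantat-survey} for all surfaces): \emph{the isotropic line fixed by a parabolic automorphism of a projective surface is spanned by the class of the fibers of a genus $1$ fibration $\pi\colon X\to B$}. Since $\Gamma$ preserves this line, it sends fibers to curves that have intersection number zero with the fibers. So it permutes the fibers.

Let $X^\circ$ be the union of the smooth fibers; it is invariant and has full measure. Endow each smooth fiber with its flat metric of area $1$. This defines a continuous, $\Gamma$-invariant norm on the line bundle $\ker D\pi$ over $X^\circ$. Almost every trajectory returns infinitely often to some compact subset of $X^\circ$, where this norm is comparable to the one given by $\kappa$. Thus the vectors of $\ker D\pi$ have exponent $0$, and $0\in\{\lambda^-,\lambda^+\}$.
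\end{proof}

\subsection{Proof of Theorem~\ref{mthm:complex}}
If $\lambda^-\geq0$, then $\mu$ is invariant by Theorem~\ref{thm:entropy}(a). Otherwise $\lambda^+\geq-\lambda^->0$, and $\mu$ is hyperbolic. The group $\Gamma$ is then non-elementary, by assumption or by Proposition~\ref{pro:elementary}. If the stable directions are transverse, $\mu$ is invariant by Theorem~\ref{thm:entropy}(b). If they are not, it is invariant by Theorem~\ref{mthm:alternative}. \qed

\subsection{Proof of Theorem~\ref{mthm:real}}
Let $\mu$ be an ergodic stationary measure on $X(\R)$, viewed as a measure on the complex surface $X$. If it is not Zariski diffuse, Corollary~\ref{cor:diffuse} shows that it is invariant or supported on an invariant curve. Suppose that it is Zariski diffuse. At a real point $x$, the differential $D_xf^n_\omega$ is the complexification of the differential of $f^n_\omega$ on $X(\R)$, which preserves the area form. So $\abs{\det D_xf^n_\omega}$ stays between two positive constants, and $\lambda^++\lambda^-=0$. By Theorem~\ref{mthm:complex}, $\mu$ is invariant.

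If there is no invariant curve, all ergodic stationary measures on $X(\R)$ are therefore invariant. By ergodic decomposition, so are all stationary measures on $X(\R)$. \qed

\begin{rem}
The area form serves only to get $\lambda^++\lambda^-=0$. It may be replaced by a density, and $X(\R)$ by any compact, invariant, totally real surface. It may also have zeros or poles along an algebraic curve: one then bounds the determinant at the return times to a compact set that avoids this curve.
\end{rem}

\end{document}
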